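\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),itemsep=0pt,parsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\FF{\mathbb{F}}\def\Fp{\mathbb{F}_p}\def\Qp{\mathbb{Q}_p}\def\Zp{\mathbb{Z}_p}
\def\ZZ{\mathbb{Z}}\def\LL{\mathbb{L}}\def\TT{\mathbb{T}}\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}\def\cD{\mathcal{D}}\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cV{\mathcal{V}}
\def\bB{\mathbf{B}}\def\bD{\mathbf{D}}\def\bT{\mathbf{T}}
\def\fm{\mathfrak{m}}\def\fsl{\mathfrak{sl}}\def\OK{\mathcal{O}_K}
\def\rbar{\overline{r}}\def\Nbar{\overline{N}}\def\x{^{\times}}
\def\eqdef{\overset{\mathrm{def}}{=}}
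\def\GL{\operatorname{GL}}\def\SL{\operatorname{SL}}\def\Ind{\operatorname{Ind}}
\def\Ord{\operatorname{Ord}}\def\gr{\operatorname{gr}}\def\tr{\operatorname{tr}}
\def\Fr{\operatorname{Fr}}\def\soc{\operatorname{soc}}\def\wt{\operatorname{wt}}
\def\ord{\mathrm{ord}}\def\ngl{\mathrm{neg}}\def\ind{\mathrm{ind}}\def\LT{\mathrm{LT}}
\newcommand{\ps}[1]{[\![#1]\!]}

\title{Quaternionic Hecke eigenspaces and local Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime, $K\neq\Qp$ a finite extension of $\Qp$, and $D$ the quaternion division algebra over $K$. Let $\pi_D$ be the representation of $D\x$ on a Hecke eigenspace of mod $p$ automorphic forms for a definite quaternion algebra, with absolutely irreducible Galois representation $\rbar$. We prove that $\pi_D$ determines the restriction of $\rbar$ to $\operatorname{Gal}(\overline K/K)$, with no assumption on this restriction, on the ramification of $K$, or on the level. This is in contrast with the case $K=\Qp$, where Hu and Wang found that the mod $p$ Jacquet--Langlands correspondence forgets extension classes. The proof constructs a local functor, in the direction opposite to Scholze's, which also recovers from $\pi_D$ the supersingular constituents of the corresponding representation of $\GL_2(K)$.
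\end{abstract}

\tableofcontents

\section{Introduction}

Fix an odd prime $p$, a totally real field $F\neq\mathbb Q$ and a place $v\mid p$ of $F$. Let $\bD$ be a totally definite quaternion algebra over $F$ which is ramified at $v$. We put $K\eqdef F_v$, $D\eqdef\bD\otimes_FK$ and $G^v\eqdef(\bD\otimes_F\mathbb A_F^{\infty,v})\x$. Our coefficient field is a large finite extension $\FF$ of $\Fp$. For a compact open subgroup $U\subseteq G^v$, let $\cA_U$ be the space of locally constant functions $\bD\x\backslash(D\x\times G^v)/U\to\FF$.

Fix such a $U$ and a continuous absolutely irreducible $\rbar:\operatorname{Gal}(\overline F/F)\to\GL_2(\FF)$. Let $\fm$ be the corresponding maximal ideal of the Hecke algebra (see \S\ref{Sec prelim}). We assume that the admissible smooth $D\x$-representation
\begin{equation}\label{Eq piD}
\pi_D\eqdef\cA_U[\fm]
\end{equation}
is nonzero. We write $\rbar_v$ for the restriction of $\rbar$ to $\operatorname{Gal}(\overline K/K)$.

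Representations of this kind go back to Serre \cite{Ser96}. Together with their analogues in the cohomology of Shimura curves ramified at $v$, they are the candidates for a mod $p$ Langlands correspondence for $D\x$. A basic requirement for such a correspondence is that $\pi_D$ should determine $\rbar_v$. The following is known.
\begin{enumerate}
\item If the quaternion algebra is split at $v$, then the eigenspace, now a representation of $\GL_2(K)$, does determine $\rbar_v$. This is a theorem of Scholze \cite[Thm.~1.5]{Sch18}, which followed work of Breuil--Diamond \cite{BD14}.
\item For $D\x$, the Gelfand--Kirillov dimension has been computed under genericity and Taylor--Wiles hypotheses, for $K=\Qp$ in \cite{Pas22,HW24} and for unramified $K$ in \cite{DLH26}. The associated graded module is studied in \cite{Zha26}.
\item For $K=\Qp$, Hu--Wang \cite[Thm.~1.3]{HW24} showed that the $D\x$-representation attached by Scholze's functor to a generic reducible non-split $\rbar_v$ depends only on the semisimplification of $\rbar_v$.
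\end{enumerate}
Thus the requirement fails for the best understood field. The Jordan--H\"older factors of $\pi_D$ cannot decide the question for other fields, since there are only finitely many irreducible representations of $D\x$ with a given central character.

We show that the failure in (iii) is special to $\Qp$.

\begin{theorem}\label{Thm main}
Suppose that $K\neq\Qp$. Then $\pi_D$ determines $\rbar_v$. More precisely, let $\pi_{D,1}$ and $\pi_{D,2}$ be as in \eqref{Eq piD}, for two sets of global data $(F_i,v_i,\bD_i,U_i,\rbar_i)$ with the same $K$ and $D$. If $\pi_{D,1}^{\oplus a_1}\cong\pi_{D,2}^{\oplus a_2}$ for some $a_1,a_2\geq1$, then $(\rbar_1)_{v_1}\cong(\rbar_2)_{v_2}$.
\end{theorem}

Here $K$ may be ramified, $\rbar_v$ and $U$ are arbitrary, and there is no Taylor--Wiles hypothesis. We do not treat Shimura curves ramified at $v$, nor the converse question of whether $\rbar_v$ determines $\pi_D$.

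Theorem \ref{Thm main} comes from a local-global compatibility statement. Let $\bB$ be obtained from $\bD$ by switching the invariants at $v$ and at one infinite place, so that $(\bB\otimes_F\mathbb A_F^\infty)\x=G\times G^v$ with $G\eqdef\GL_2(K)$. For $J\subseteq G$ compact open, let $X_{UJ}$ be the Shimura curve of level $UJ$. By the Eichler--Shimura relation and \cite{BLR91} we have
\begin{equation}\label{Eq Pi}
\Pi\eqdef\varinjlim_JH^1_{\text{\'et}}(X_{UJ,\overline F},\FF)[\fm]\cong\rbar\otimes_\FF\pi
\end{equation}
for an admissible smooth representation $\pi$ of $G$. We call a smooth representation $V$ of $G$ \textbf{negligible} if it has no supersingular irreducible subquotient. We write $V^\ngl$ for the largest negligible subrepresentation of $V$, and $W_K$ for the Weil group of $K$.

\begin{theorem}\label{Thm functor}
Let $K$ be any finite extension of $\Qp$. There is an additive functor $\cV$, depending only on $K$ and $D$, from smooth representations of $D\x$ to smooth representations of $G$ with a commuting action of $W_K$, with the following property. For every $\pi_D$ as in \eqref{Eq piD} there is a $W_K\times G$-equivariant injection
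\[
\cV(\pi_D)\hookrightarrow\rbar_v\otimes_\FF(\pi/\pi^\ngl)
\]
with negligible cokernel. In particular, $\pi_D$ determines the supersingular subquotients of $\pi$.
\end{theorem}

The hypothesis $K\neq\Qp$ is used only to prove that $\pi\neq\pi^\ngl$.

Let us outline the proof. Scholze's argument rests on the $p$-adic uniformization of a whole Shimura curve. In our situation $\cA_U$ only sees the supersingular locus of $X_{UJ}$. For $\ell$-adic coefficients this would be enough, because the contribution of the ordinary locus is parabolically induced. For $\Fp$-coefficients it is not: over $\Qp$, Chojecki \cite{Cho15} showed that $H^1_c$ of the Lubin--Tate tower contains no supersingular representation.

We use instead a variant $\cL$ of the sheaf $\cO^+/p$, which has no higher cohomology on the ordinary locus at infinite level. Put $\LL\eqdef\mathbb C_p^\flat/\fm_{\mathbb C_p^\flat}$. We obtain an exact sequence
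\[
0\to\Ind_B^GV_0\to\Psi(\pi_D)\to\Pi\otimes_{\Fp}\LL\to\Ind_B^GV_1,
\]
where $\Psi$ is a local functor and $V_0,V_1$ are smooth representations of the Borel subgroup $B$. The unipotent radical need not act trivially on $V_0$ and $V_1$, so the outer terms need not be negligible. Indeed, every smooth representation of $G$ embeds in some $\Ind_B^GV$.

We deal with the two ends separately. On the right, the Frobenius forces the last map to have negligible image. On the left, we must recognize $\Ind_B^GV_0$ inside $\Psi(\pi_D)$ without using global data. The key point is that an admissible \emph{quotient} of any $\Ind_B^GV$ is negligible as soon as its Gelfand--Kirillov dimension is at most $[K:\Qp]$. We can therefore divide $\Psi(\pi_D)$ by the images of all induced representations at once. The Frobenius invariants of the result give $\cV(\pi_D)$.

This requires the bound $\dim\pi\leq[K:\Qp]$. For unramified $K$ and generic $\rbar_v$, under Taylor--Wiles hypotheses, it is proved in \cite{BHHMS23,HW22}. Sorgdrager \cite{Sor26} proved it for any $K$ for Banach representations with an infinitesimal character. We include a proof of the mod $p$ statement that we need. It applies Sorgdrager's method to the infinitesimal character in families of \cite{DPS25}.

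\subsection*{Organization of the article}

In \S\ref{Sec prelim} we collect standard facts. In \S\ref{Sec induced} we prove the statement on quotients of induced representations. In \S\ref{Sec size} we bound the dimension of $\pi$ and show that $\pi$ is not negligible if $K\neq\Qp$. The functor $\cV$ is defined in \S\ref{Sec functor} and related to Shimura curves in \S\ref{Sec curves}. The two theorems are proved in \S\ref{Sec main}.

\subsection*{Notation}

We write $d=ef$ for $[K:\Qp]$, where $e$ is the ramification index, and $\varpi$ for a uniformizer of $K$. Let $C=\mathbb C_p$, with residue field $k$ and tilt $C^\flat$, and let $\fm^\flat$ be the maximal ideal of $\cO_{C^\flat}$. Let $E/\Qp$ be a finite extension containing all conjugates of $K$, with ring of integers $\cO$, uniformizer $\varpi_E$ and residue field $\FF$. The valuation $v_p$ satisfies $v_p(p)=1$.

Let $B=TN$ be the upper triangular Borel subgroup of $G$ and $\overline B=T\Nbar$ its opposite. We put $K_n\eqdef1+p^n\operatorname{M}_2(\OK)$ for $n\geq1$, and write $B_n,T_n,N_n,\Nbar_n$ for the intersections of $B,T,N,\Nbar$ with $K_n$. We put $N_0\eqdef N\cap\GL_2(\OK)$, and view $Z_1\eqdef1+\varpi\OK$ as a central subgroup. The group $H\eqdef K_2\cap\SL_2(K)$ is uniform of dimension $3d$, and $K_2Z_1=H\times Z_1$. Smooth representations are over $\FF$, and $(-)^\vee$ is the Pontryagin dual.

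\section{Preliminaries}\label{Sec prelim}

An irreducible smooth representation of $G$ is called \textbf{supersingular} here if it is not a subquotient of $\Ind_B^GW$ for any finite-dimensional smooth representation $W$ of $T$. For absolutely irreducible admissible representations this is the usual notion \cite{BL94}. Negligible representations are stable under subquotients, extensions and sums. Hence $V^\ngl$ exists, and $(V/V^\ngl)^\ngl=0$.

Admissible representations of a $p$-adic analytic group are stable under subquotients and satisfy the descending chain condition, since their duals are noetherian. For an admissible representation $V$ of $G$ we write $\dim V$ for its Gelfand--Kirillov dimension. We have $\dim V\leq c$ if and only if $\dim_\FF V^{K_n}=O(p^{cn})$, and this condition is stable under subquotients and extensions (see \cite[Prop.~2.18]{EP20} and \cite[\S5.1]{BHHMS23}).

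\begin{lemma}\label{Lem negligible}
\begin{enumerate}
\item If $W$ is an admissible representation of $B$, then $\Ind_B^GW$ is negligible.
\item Let $V$ be an admissible representation of $G$, and let $V^\circ$ be the kernel of the natural map $V\to\Ind_B^GV_N$. Then $V/V^\circ$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The group $N$ acts trivially on $W$, as in \cite[Lemma~3.3]{Cho15}. Indeed, let $t=\operatorname{diag}(p,1)$. The spaces of invariants under the groups $t^jB_mt^{-j}$, $j\in\ZZ$, are nested and have the same finite dimension, so they are equal. Thus $W$ is the union of the finite-dimensional $T$-representations $W^{T_m}$.

(ii). The coinvariants $V_N$ are admissible by \cite[Thm.~3.4.7, Prop.~3.6.2]{Eme10b}, so (i) applies.
\end{proof}

Let $\Sigma$ be a finite set of places of $F$ containing those above $p$ and $\infty$ and those where $\bD$, $U$ or $\rbar$ is ramified. Let $\TT\eqdef\cO[T_w,S_w^{\pm1}:w\notin\Sigma]$ be the usual Hecke algebra. The ideal $\fm$ is generated by $\varpi_E$ and the elements
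\[
T_w-\tr\rbar(\operatorname{Frob}_w),\qquad \mathbf N(w)S_w-\det\rbar(\operatorname{Frob}_w),
\]
where $\operatorname{Frob}_w$ is a geometric Frobenius. By the Chebotarev density theorem, enlarging $\Sigma$ changes neither $\pi_D$ nor $\Pi$. We normalize the adelic action on the Shimura curves so that $\rbar$ is the representation appearing in \eqref{Eq Pi}. The other usual convention differs by $g\mapsto g/\operatorname{Nrd}(g)$ and replaces $\rbar$ with $\rbar^\vee(-1)$.

We put
\[
\widetilde\Pi\eqdef\varinjlim_nH^1(X_{UK_nZ_1,\overline F},\FF)_\fm,\qquad
P\eqdef\Big(\varinjlim_nH^1(X_{UK_nZ_1,\overline F},E/\cO)_\fm\Big)^\vee,\qquad\Lambda\eqdef\cO\ps H.
\]

\begin{lemma}\label{Lem P}
The $\Lambda$-module $P$ is nonzero and finite free. We have $P/\varpi_EP=\widetilde\Pi^\vee$ and $\widetilde\Pi[\fm]=\Pi$.
\end{lemma}

\begin{proof}
Since $K_2Z_1/Z_1\cong H$ is torsion-free, there are no elliptic points at level $UK_2Z_1$, and the curves $X_{UK_nZ_1}$ form an \'etale tower with group $H$. Since $\rbar$ is absolutely irreducible, $H^0$ and $H^2$ of all our curves vanish after localization at $\fm$. Hence $P$ is $\varpi_E$-torsion-free with reduction $\widetilde\Pi^\vee$. By the Hochschild--Serre spectral sequence, $\widetilde\Pi^H$ is finite-dimensional and $H^1(H,\widetilde\Pi)=0$. So $P$ is finite free.

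The same spectral sequence gives $\widetilde\Pi[\fm]=\Pi^{Z_1}$. The operators $S_w$ act on $\Pi$ by scalars, so the adelic centre acts by a character. This character is trivial on the pro-$p$ group $Z_1$, whence $\Pi^{Z_1}=\Pi$.

Finally, as $\pi_D\neq0$, the Deligne--Serre lemma lifts $\fm$ to an automorphic representation of $\bD\x$ of trivial weight with nonzero $U$-invariants. It is not a character, as $\rbar$ is absolutely irreducible. Its Jacquet--Langlands transfer to $\bB\x$ shows that $\Pi\neq0$.
\end{proof}

Let $\bT$ be the closure of the image of $\TT$ in $\operatorname{End}_\Lambda(P)$. It is a complete noetherian local ring, and it carries a deformation $r_\bT$ of $\rbar$ with $\tr r_\bT(\operatorname{Frob}_w)=T_w$ (see \cite[\S5]{Sch18}). We fix a local surjection $\cO\ps z=\cO\ps{z_1,\ldots,z_m}\twoheadrightarrow\bT$.

\section{Quotients of induced representations}\label{Sec induced}

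This section is purely local, and its goal is Proposition \ref{Prop induced}. The first lemma is proved by differentiating a group action, a device familiar from \cite{AWZ08}.

\begin{lemma}\label{Lem invariants}
Let $m\geq1$ and $A\eqdef\FF\ps{\Nbar_m}$, with $T_m$ acting by conjugation. Then $\operatorname{Frac}(A)^{T_m}=\FF$.
\end{lemma}

\begin{proof}
Write $A=\FF\ps{b_1,\ldots,b_d}$, where the $1+b_i$ form a basis of $\Nbar_m\cong\Zp^d$. Let $\mathfrak n$ be the maximal ideal of $A$ and $\partial_i\eqdef(1+b_i)\partial/\partial b_i$. For $j\geq m$, some $\gamma_j\in T_m$ acts on $\Nbar_m$ by multiplication by $1+p^j$. It sends $1+b_i$ to $(1+b_i)(1+b_i^{p^j})$, so
\[
\gamma_j(x)\equiv x+\textstyle\sum_ib_i^{p^j}\partial_ix\pmod{\mathfrak n^{2p^j}}\qquad\text{for all }x\in A.
\]
Suppose that $x/y\neq0$ is invariant, and put $h_i\eqdef y\partial_ix-x\partial_iy$. Then $\sum_ib_i^{p^j}h_i\in\mathfrak n^{2p^j}$ for all $j\geq m$. If the $h_i$ are not all zero, let $c$ be the least of their orders and take $p^j>c$. In degree $p^j+c$ the terms $b_i^{p^j}h_i$ involve disjoint sets of monomials, so they cannot cancel. This is a contradiction.

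Hence all the $\partial_i$ kill $xy^{p-1}$, and $x/y$ is a $p$-th power. Its $p$-th root is again invariant, so $x/y$ is a $p^n$-th power for every $n$. As $A$ is factorial, $x/y$ is a unit of $A$, and then a constant.
\end{proof}

\begin{proposition}\label{Prop induced}
Let $V$ be any smooth representation of $B$, and let $\pi'$ be an admissible representation of $G$ with $\dim\pi'\leq d$. Then every $G$-equivariant map $\alpha:\Ind_B^GV\to\pi'$ has negligible image.
\end{proposition}

\begin{proof}
The ring $\mathcal C\eqdef C^\infty(B\backslash G,\FF)$ acts on $\Ind_B^GV$ by multiplication. The set $\mathcal K\eqdef\{\psi:\alpha(\mathcal C\psi)=0\}$ is a $G$-stable $\mathcal C$-submodule. By a partition of unity it equals $\Ind_B^GV'$, where $V'\eqdef\{\psi(1):\psi\in\mathcal K\}$. Replacing $V$ with $V/V'$, we may assume that $\mathcal K=0$. By Lemma \ref{Lem negligible}(i), it then suffices to show that $V^{B_m}$ is finite-dimensional for each $m\geq1$.

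For $\phi\in C^\infty(\Nbar_m,\FF)$ and $u\in V$, let $[\phi,u]$ be the function supported on $B\Nbar_m$ which sends $b\overline n$ to $\phi(\overline n)bu$. Since $\mathcal K=0$, we have
\begin{equation}\label{Eq faithful}
\alpha([\phi,u])=0\text{ for all }\phi\quad\Longrightarrow\quad u=0.
\end{equation}
Let $u_1,\ldots,u_r\in V^{B_m}$ be linearly independent, and let $W$ be the span of all the $[\phi,u_i]$. Since $K_m=B_m\Nbar_m$, we have $W\cong(\Ind_{B_m}^{K_m}\FF)^{\oplus r}$ as a representation of $K_m$. For $n\geq m$, the space $W^{K_n}=W^{\Nbar_n}$ therefore has dimension $rp^{d(n-m)}$.

Let $A$ be as in Lemma \ref{Lem invariants}. Then $W^\vee=A^r$, with $T_m$ acting coordinatewise, and $M\eqdef\alpha(W)^\vee$ is a $T_m$-stable $A$-submodule of $A^r$. The reduced echelon basis of $M\otimes_A\operatorname{Frac}(A)$ is unique, hence fixed by $T_m$. By Lemma \ref{Lem invariants} its entries lie in $\FF$. If $M$ had rank less than $r$, it would thus lie in a hyperplane $\sum c_ix_i=0$ with $c_i\in\FF$ not all zero. This means that $\alpha([\phi,\sum c_iu_i])=0$ for all $\phi$, contradicting \eqref{Eq faithful}.

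So $A^r/M=(W\cap\ker\alpha)^\vee$ is a torsion $A$-module, and $(W\cap\ker\alpha)^{\Nbar_n}$ has dimension $O(p^{(d-1)n})$. It follows that
\[
\dim_\FF(\pi')^{K_n}\geq rp^{d(n-m)}-O(p^{(d-1)n}).
\]
The left side is at most $cp^{dn}$, for a constant $c$ depending only on $\pi'$. Letting $n\to\infty$ gives $r\leq cp^{dm}$.
\end{proof}

\section{The size of the eigenspace for \texorpdfstring{$\GL_2(K)$}{GL2(K)}}\label{Sec size}

We prove the two properties of $\Pi$ that we need, namely Proposition \ref{Prop GK} and Proposition \ref{Prop supersingular}.

\subsection{The Casimir operator}

Let $\cD(H)$ be the algebra of $E$-valued locally $\Qp$-analytic distributions on $H$ (see \cite[\S4]{ST03}). It contains the enveloping algebra of $\fsl_2(K)\otimes_{\Qp}E=\prod_{\sigma:K\to E}\fsl_2(E)$. Fix one embedding $\sigma$, and let $\Delta$ be the Casimir element of the $\sigma$-factor for the form $\tr(xy)$. It is central in $\cD(H)$, and $2\Delta+1$ acts on $\operatorname{Sym}^a$ by $(a+1)^2$. The next lemma is an instance of the infinitesimal character in families of \cite{DPS25}. We recall the argument.

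\begin{lemma}\label{Lem Casimir}
There is a series $s\in E\ps z$, convergent on the open unit polydisc, such that $2\Delta+1=s$ as endomorphisms of $\cD(H)\otimes_\Lambda P$.
\end{lemma}

\begin{proof}
The Sen polynomial of $r_\bT|_{\operatorname{Gal}(\overline K/K)}$ varies analytically on the generic fibre of $\operatorname{Spf}\bT$ (\cite{Sen88}, \cite{BC08}). This generic fibre is closed in the open polydisc, which is quasi-Stein. We let $s$ be an extension to the polydisc of the discriminant of the $\sigma$-component of the Sen polynomial.

Some power of the ideal $(z)$ maps $P$ into $\fm_\Lambda P$, where $\fm_\Lambda$ is the maximal ideal of $\Lambda$. Hence $s$ converges to an endomorphism of the finite free module $\cD(H)\otimes_\Lambda P$, and $2\Delta+1-s$ is given by a matrix of distributions.

Let $V=\bigotimes_{\sigma'}(\operatorname{Sym}^{a_{\sigma'}}\otimes\det^{-a_{\sigma'}/2})$ be an irreducible algebraic representation of $\operatorname{Res}_{K/\Qp}\operatorname{PGL}_2$. The space $V\otimes_\Lambda P$ is dual to $H^1(X_{UK_2Z_1,\overline F},V^*)_\fm$. So $\bT$ acts on it semisimply, through Hilbert eigenforms of weight $a_\sigma+2$ at $\sigma$. The two $\sigma$-Hodge--Tate weights of such a form differ by $a_\sigma+1$ (see \cite{Ski09}). Hence $2\Delta+1-s$ acts by zero on $V\otimes_\Lambda P$.

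The entries of our matrix thus kill all algebraic functions on $H$. These are dense in the locally analytic functions, by Amice's theorem applied to the adjoint embedding of $H$. So the matrix is zero.
\end{proof}

We now choose coordinates. Let $\cO_0$ be the ring of integers of the maximal unramified subfield of $K$, and let $\xi_1,\ldots,\xi_{3f}$ be a $\Zp$-basis of $\fsl_2(\cO_0)$. Consider the dual of the lattice $\log H=p^2\fsl_2(\OK)$ for the pairing $\operatorname{Tr}_{K/\Qp}\tr(xy)$. As $p$ is odd, it has a basis of the form $c\varpi^{-j}\xi_l$ with $c\in K\x$, $0\leq j<e$ and $1\leq l\leq3f$. Let $(x_{jl})$ be the dual basis of $\log H$, and put $b_{jl}\eqdef\exp(x_{jl})-1\in\Lambda$. Then $x_{jl}=\log(1+b_{jl})$ in $\cD(H)$. The expression of $\Delta$ in terms of dual bases is
\begin{equation}\label{Eq Delta}
\Delta=\sigma(c)^2\tr(L^2),\qquad L\eqdef\textstyle\sum_{j,l}\sigma(\varpi^{-j}\xi_l)\log(1+b_{jl})\in\operatorname{M}_2(\cD(H)).
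\end{equation}

\subsection{Filtrations}

Let $S\eqdef\Lambda\ps z$. After ordering the $b_{jl}$, each element of $S$ is uniquely of the form $\sum c_{\alpha\beta}z^\alpha b^\beta$ with $c_{\alpha\beta}\in\cO$. We give $b_{jl}$ the weight $p^{j/e}\in[1,p)$ and write $\wt(\beta)$ for the total weight of $b^\beta$. For $\theta>0$ and $0<\eta<1/(2p)$ we put
\[
\nu\big(\textstyle\sum c_{\alpha\beta}z^\alpha b^\beta\big)\eqdef\min_{\alpha,\beta}\big(v_p(c_{\alpha\beta})+\theta|\alpha|+\eta\wt(\beta)\big).
\]
We fix a presentation $P=S^r/I$ and give $P$ the quotient filtration. We write $\varepsilon$ for the symbol of $\varpi_E$.

\begin{lemma}\label{Lem graded}
\begin{enumerate}
\item The function $\nu$ defines a ring filtration, and $\gr S$ is the commutative polynomial ring $\FF[\varepsilon,z,b]$.
\item There are $\theta>0$ and a finitely generated $\FF[z,b]$-module $Q$ such that $\gr P\cong\FF[\varepsilon]\otimes_\FF Q$ for all sufficiently small $\eta$.
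\end{enumerate}
\end{lemma}

\begin{proof}
(i). Commutators in $H$ are $p^2$-th powers. So if $b,b'$ are two of the variables, each term of $bb'-b'b$ has a coefficient divisible by $p$ or has degree at least $p^2$. Hence
\[
\nu(bb'-b'b)\geq\min(1,p^2\eta)>2p\eta>\nu(b)+\nu(b').
\]
Reordering a word in the variables therefore changes it only by terms whose value is larger by a fixed positive amount. This proves (i).

(ii). We well-order the monomials $z^\alpha b^\beta u_i$ of $S^r=\bigoplus Su_i$ first by $|\alpha|$, then by $\wt(\beta)$, and then lexicographically. The leading monomial of a nonzero element of $S^r/\varpi_E$ is the smallest one that occurs in it. By Dickson's lemma there are $\phi_1,\ldots,\phi_t\in I$ such that the leading monomial of any nonzero reduction of an element of $I$ is a multiple of that of some $\phi_i\bmod\varpi_E$. Call a monomial \emph{standard} if it is not such a multiple.

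Let $(\alpha_i,\beta_i)$ be the exponents of the leading monomial of $\phi_i\bmod\varpi_E$. Choose $\theta$ with $\theta|\alpha_i|<v_p(\varpi_E)$ for all $i$. For small $\eta$ we have
\[
\theta|\alpha_i|+\eta\wt(\beta_i)<\min\big(v_p(\varpi_E),\theta(|\alpha_i|+1)\big).
\]
The symbol $g_i$ of $\phi_i$ is then the part of $\phi_i\bmod\varpi_E$ of bidegree $(|\alpha_i|,\wt(\beta_i))$. It lies in $\FF[z,b]^r$ and does not depend on $\eta$. We put $Q\eqdef\FF[z,b]^r/(g_1,\ldots,g_t)$. Each bidegree contains finitely many monomials, so $Q$ is spanned by the standard monomials.

It remains to see that the $g_i$ generate $\gr I$. Let $x\in I$. By successive approximation we can write $x=\sum a_i\phi_i+x'$, where $\nu(a_i)+\nu(\phi_i)\geq\nu(x)$ and only standard monomials occur in $x'$. If $x'\neq0$, divide it by the largest possible power of $\varpi_E$. The result lies in $I$, because $P$ is $\varpi_E$-torsion-free, and its reduction has a standard leading monomial. This is impossible. Hence $x'=0$, and the symbol of $x$ lies in $(g_1,\ldots,g_t)$.
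\end{proof}

Following \cite{Sor26}, we now take the symbol of $\Delta$ for a sequence of values of $\eta$.

\begin{proposition}\label{Prop GK}
We have $\dim\Pi\leq d$.
\end{proposition}

\begin{proof}
Fix $\theta$ and $Q$ as in Lemma \ref{Lem graded}. For small $\eta$, let $\widehat S$ and $\widehat P$ be the completions of $S[1/p]$ and $P[1/p]$. Then $\gr\widehat P=\FF[\varepsilon^{\pm1}]\otimes Q$. The ring $\widehat S$ contains $\cD(H)$ and $s$, and the natural map $\cD(H)\otimes_\Lambda P\to\widehat P$ is continuous with dense image. By Lemma \ref{Lem Casimir} and \eqref{Eq Delta}, the element $\tr(L^2)$ acts on $\widehat P$ as $s'\eqdef(s-1)/(2\sigma(c)^2)$. Note that $\nu(s')$ does not depend on $\eta$.

For $n=j+ei$ with $0\leq j<e$ and $i\geq0$, put
\[
y_n\eqdef\textstyle\sum_l\overline{\sigma(\xi_l)}\,b_{jl}^{p^i}\in\fsl_2(\FF[b]).
\]
In the series $\log(1+b_{jl})$, only the terms $b_{jl}^{p^i}/p^i$ can have minimal value. The corresponding terms of $L$ have value $\eta p^{n/e}-n/e$, which is a strictly convex function of $n$. Given a large $n$, take
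\[
\eta=\big(e\,p^{n/e}(p^{1/e}-1)\big)^{-1}.
\]
The minimum $\mu_n$ of this function is then attained exactly at $n$ and $n+1$. As $n\to\infty$, we have $\eta\to0$ and $\mu_n\to-\infty$.

The symbol of $L$ is $\lambda y_n+\lambda'y_{n+1}$, where $\lambda$ and $\lambda'$ are nonzero multiples of two different powers of $\varepsilon$. For large $n$ we have $2\mu_n<\nu(s')$, so $\tr((\lambda y_n+\lambda'y_{n+1})^2)$ kills $\FF[\varepsilon^{\pm1}]\otimes Q$. Separating the powers of $\varepsilon$, we find that
\begin{equation}\label{Eq chain}
\tr(y_n^2)\quad\text{and}\quad\tr(y_ny_{n+1})\quad\text{kill }Q\text{ for all large }n.
\end{equation}

We claim that the common zero locus of the polynomials \eqref{Eq chain} in $\operatorname{Spec}\overline{\FF}[b]$ has dimension at most $d$. Fix a large multiple $n$ of $e$, and let $\Fr$ raise matrix entries to the $p$-th power. Since $\cO_0\otimes_{\Zp}\overline\FF\cong\overline\FF^f$, the map $b\mapsto(y_n,\ldots,y_{n+d-1})$ is a linear isomorphism followed by powers of $\Fr$ on the factors. So it is injective on points. Moreover $y_{n+d}=\Fr^f(y_n)$.

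The trace form on $\fsl_2$ is nondegenerate of rank $3$. Hence at a point of the zero locus, any two consecutive vectors among $y_n,\ldots,y_{n+d}$ lie on a common isotropic line. If none of these vectors is zero, they all lie on one line, which is fixed by $\Fr^f$. There are finitely many such lines, so this part of the locus has dimension at most $d$. If exactly $a\geq1$ of $y_n,\ldots,y_{n+d-1}$ vanish, the others form at most $a$ cyclic runs. A run of length $\ell$ depends on one isotropic line and $\ell$ scalars. This part has dimension at most $a+(d-a)=d$, and the claim follows.

The module $\gr\Pi^\vee=\gr(P/\fm P)$ is a quotient of $Q/zQ$. It is therefore a finitely generated $\FF[b]$-module of dimension at most $d$. For $n\geq2$, the dual of $\Pi^{K_n}$ is a quotient of $\Pi^\vee/\sum b_{jl}^{p^{n-2}}\Pi^\vee$. Its dimension over $\FF$ is at most that of $\gr\Pi^\vee/\sum b_{jl}^{p^{n-2}}\gr\Pi^\vee$, which is $O(p^{dn})$.
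\end{proof}

\subsection{Supersingular subquotients}

We use Emerton's functor $\Ord_B$, which preserves admissibility and is right adjoint to $\Ind_{\overline B}^G$ on admissible representations \cite[Thm.~3.3.3, Thm.~4.4.6]{Eme10a}. Put $t\eqdef\operatorname{diag}(p,1)$. For a smooth representation $V$ of $B$, let $h$ be the endomorphism of $H^i(N_0,V)$ given by the action of $t$ followed by corestriction from $tN_0t^{-1}$ to $N_0$. The functors $O^i(V)\eqdef H^i(N_0,V)[h^{-1}]$ form a $\delta$-functor and commute with filtered colimits. If $V$ is an admissible representation of $G$, then $O^0(V)=\Ord_BV$ by \cite[Lemma~3.2.1]{Eme10b}. The vanishing of $O^1$ below is the phenomenon used in \cite{Hau16} to compute extensions of principal series.

\begin{proposition}\label{Prop supersingular}
If $K\neq\Qp$, then $\Pi$ is not negligible.
\end{proposition}

\begin{proof}
We first show that $O^1$ vanishes on negligible admissible representations. After extending $\FF$, an irreducible negligible representation has a finite $B$-stable filtration whose graded pieces are characters or twists of $C_c^\infty(N,\FF)$, by \cite{BL94}. The latter have no higher $N_0$-cohomology. On $H^1(N_0,\FF)$, the corestriction is dual to the transfer $\OK\to p\OK$, which is multiplication by $p^d$. As $d\geq2$, it vanishes. This settles the irreducible case. In general, Zorn's lemma gives a maximal subrepresentation on which $O^1$ vanishes. The quotient by it is admissible and has no irreducible subrepresentation, so it is zero.

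Thus $\Ord_B$ is exact on negligible admissible representations. The same filtration shows that it kills no infinite-dimensional irreducible one, because the characteristic function of $N_0$ is an eigenvector of $h$ with nonzero eigenvalue.

Suppose that $\Pi$ is negligible. Each $\widetilde\Pi[\fm^{j+1}]/\widetilde\Pi[\fm^j]$ embeds in a finite sum of copies of $\Pi$, so $\widetilde\Pi$ is negligible as well. Let $V$ be the cokernel of the adjunction map $\Ind_{\overline B}^G\Ord_B\widetilde\Pi\to\widetilde\Pi$. By exactness $\Ord_BV=0$, so all irreducible subquotients of $V$ are finite-dimensional. Hence $\SL_2(K)$ acts trivially on them. This group is perfect, so it has no invariants in $V/V^{\SL_2(K)}$. That quotient therefore has no irreducible subrepresentation, and is zero. As $Z_1\SL_2(K)$ is open in $G$, the space $V$ is finite-dimensional.

Finally, $\Ord_B\widetilde\Pi$ is an admissible representation of the $d$-dimensional group $T/Z_1$, and $\#\PP^1(\OK/p^n)=O(p^{dn})$. So the induced representation has dimension at most $2d$, and $\dim\widetilde\Pi\leq2d$. But $\dim\widetilde\Pi=3d$ by Lemma \ref{Lem P}.
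\end{proof}

\section{The local functor}\label{Sec functor}

We introduce the coefficient sheaf $\cL$, and then define $\cV$ in Definition \ref{Def functor}.

The $\cO_{C^\flat}$-module $\LL\eqdef C^\flat/\fm^\flat$ has a bijective Frobenius $\varphi$. We have $\LL^{\varphi=1}=\Fp$, and the submodule killed by $\fm^\flat$ is $k$.

\begin{lemma}\label{Lem Frobenius}
Let $W$ be a $k$-vector space with a bijective Frobenius-semilinear endomorphism $\varphi$. Let $\lambda:\LL\to W\otimes_k\LL$ be an $\cO_{C^\flat}$-linear map commuting with $\varphi$. If $\lambda(1)=0$, then $\lambda=0$.
\end{lemma}

\begin{proof}
Write a nonzero $y\in W\otimes_k\LL$ as $\sum w_i\otimes a_i$, with the $w_i$ linearly independent and $|a_i|\geq1$, and put $\|y\|\eqdef\max|a_i|$. Then $\|\varphi(y)\|=\|y\|^p$. For $c\in\cO_{C^\flat}$, we have $cy\neq0$ if and only if $|c|\|y\|\geq1$, and in that case $\|cy\|=|c|\|y\|$.

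Suppose that $\lambda(a)\neq0$, so that $|a|\geq1$. From $\lambda(a)=a^{1-p}\lambda(a^p)=a^{1-p}\varphi(\lambda(a))$ we get $\|\lambda(a)\|=|a|$. Hence $\lambda(1)=a^{-1}\lambda(a)\neq0$.
\end{proof}

Let $X$ be a rigid space over $C$, viewed as an adic space. On its pro-\'etale site \cite{Sch13} we put
\[
\cL\eqdef\widehat\cO^{\flat+}_X\otimes_{\cO_{C^\flat}}\LL,\qquad\text{where }\widehat\cO_X^{\flat+}=\varprojlim_\varphi\cO_X^+/p.
\]
This is a filtered colimit of sheaves $\widehat\cO_X^{\flat+}/a$. A power of $\varphi$ identifies each of these with some $\cO_X^+/a'$ with $|a'|\geq|p|$. So $\cL$ comes from the \'etale site.

\begin{lemma}\label{Lem sheaf}
\begin{enumerate}
\item If $\varprojlim X_n$ is an affinoid perfectoid pro-\'etale tower with limit $\operatorname{Spa}(A,A^+)$, then $\varinjlim H^i(X_n,\cL)$ equals $A^{\flat+}\otimes_{\cO_{C^\flat}}\LL$ for $i=0$ and vanishes for $i>0$.
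\item If $X$ is proper and smooth, then $H^i(X,\cL)=H^i(X,\Fp)\otimes_{\Fp}\LL$.
\item If $X$ is proper, $W\subseteq X$ is a quasi-compact open subset and $Y\eqdef X\setminus\overline W$, then there is a long exact sequence
\[
\cdots\to H^i_c(Y,\cL)\to H^i(X,\cL)\to H^i(W,\cL)\to H^{i+1}_c(Y,\cL)\to\cdots.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On quasi-compact and quasi-separated objects we have $R\Gamma(\cL)=R\Gamma(\widehat\cO^{\flat+})\otimes^{\mathbf L}\LL$. The functor $-\otimes^{\mathbf L}\LL$ kills almost zero modules, since tensoring with $C^\flat$ or with $\fm^\flat$ does. Thus (i) follows from almost acyclicity \cite[Lemmas~4.10, 5.10]{Sch13}, and (ii) follows by d\'evissage from the primitive comparison theorem \cite[Thm.~5.1]{Sch13}.

For (iii), let $u:W\to X$ be the inclusion. The stalk of $\cL$ at a geometric point $x=\operatorname{Spa}(C',C'^+)$ is $C'^\flat/\fm_{C'^\flat}$, which does not depend on $C'^+$. The space $x\times_XW$ is empty if $x\notin\overline W$, and is of the form $\operatorname{Spa}(C',C''^+)$ otherwise. By \cite[Prop.~2.6.1]{Hub96}, the complex $Ru_*\cL$ is therefore the direct image of $\cL|_{\overline W}$. So (iii) is the sequence attached to the decomposition $X=Y\sqcup\overline W$.
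\end{proof}

Let $\cM_n=\bigsqcup_{i\in\ZZ}\cM_n^{(i)}$ be the Lubin--Tate space of height $2$ and level $K_n$ over $C$, decomposed according to the height of the quasi-isogeny. The group $G\times D\x\times W_K$ acts on this tower; we normalize the action to match the convention of \S\ref{Sec prelim}. The group $D\x$ permutes the indices $i$ transitively, with stabilizer $\cO_D\x$. We put
\[
\cH^{(i)}\eqdef\varinjlim_nH^1_c(\cM_n^{(i)},\cL).
\]
The action of $\cO_D\x$ on $\cH^{(i)}$ is smooth. Indeed, $H^1_c(\cM_n^{(i)},\cL)$ is the colimit of the groups $H^1(W',j_!\cL)$, where $j:W\to W'$ is an inclusion of quasi-compact open subsets with $\overline W\subseteq W'$. An open subgroup of $\cO_D\x$ preserves $W$ and $W'$, and it acts smoothly on this group by \cite[Prop.~2.8, Lemma~2.10]{Sch18}.

\begin{definition}\label{Def functor}
For a smooth representation $\tau$ of $D\x$, we put
\[
\Psi(\tau)\eqdef\Big(\prod_{i\in\ZZ}\tau\otimes_{\Fp}\cH^{(i)}\Big)^{D\x}.
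\]
Let $\Psi(\tau)^\ind$ be the sum of the images of all $G$-equivariant maps $\Ind_B^GV\to\Psi(\tau)$, where $V$ runs over the smooth representations of $B$. We put
\[
\cV'(\tau)\eqdef\big(\Psi(\tau)/\Psi(\tau)^\ind\big)^{\varphi=1},\qquad\cV(\tau)\eqdef\cV'(\tau)/\cV'(\tau)^\ngl.
\]
\end{definition}

Projection to the factor $i=0$ identifies $\Psi(\tau)$ with $(\tau\otimes\cH^{(0)})^{\cO_D\x}$, so $\Psi(\tau)$ is a smooth representation of $G$. The actions of $W_K$ and $\varphi$ are $\FF$-linear and commute with each other and with $G$. Hence they preserve $\Psi(\tau)^\ind$. The functor $\Psi$ is left exact, and $\cV$ is additive.

\section{The supersingular and the ordinary locus}\label{Sec curves}

We compute the terms of Lemma \ref{Lem sheaf}(iii) for the tower of Shimura curves. The outcome is Corollary \ref{Cor sequence}.

Choose an open normal subgroup $U'\subseteq U$, and enlarge $\Sigma$ accordingly. We take $U'$ small enough for the results of \cite{Car86a} to apply, and such that for all $g\in G^v$ we have
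\begin{equation}\label{Eq small}
\bD\x\cap(\cO_D\x\times gU'g^{-1})=\Gamma\subseteq Z_1,\qquad\text{where }\Gamma\eqdef F\x\cap(\OK\x\times U').
\end{equation}
The inclusion in $Z_1$ can be arranged by Chevalley's theorem on congruence subgroups of $\cO_F\x$. Let $X_n$ be the adic space over $C$ attached to $X_{U'K_n}$. We use the following results of Carayol (\cite[\S\S1.4, 6, 7, 9, 11]{Car86a}, see also \cite[\S\S9--10]{Car86b}).
\begin{enumerate}[label=(C\arabic*)]
\item For open $U''\subseteq U'$, the curve of level $U''\GL_2(\OK)$ has a smooth proper model over $\OK$, and the transition maps are finite \'etale. The limit of these models carries a $G^v$-equivariant $\varpi$-divisible $\OK$-module $\cG$ of dimension $1$ and height $2$. At each $k$-point, $\cG$ is the universal deformation of its fibre. Level structures at $v$ are bases of $\cG[p^n]$, and $G$ acts on the tower through isogenies of $\cG$.
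\item The supersingular points, where $\cG$ is connected, are finite in number at each level and meet every component of the special fibre. Let $X_n^\ord\subseteq X_n$ be the preimage of their complement, which is affinoid, and let $Y_n$ be the complement of the closure of $X_n^\ord$. Then
\[
Y_n\cong\bD\x\backslash(\cM_n\times G^v/U'),
\]
compatibly with $n$ and with the actions of $G$, $W_K$, $U$ and the Hecke correspondences.
\end{enumerate}
From now on, \emph{Hecke operators} means the operators $T_w$ and $S_w$ together with the elements of $U/U'$.

\begin{proposition}\label{Prop ss}
We have $\FF\otimes_{\Fp}\varinjlim_nH^1_c(Y_n,\cL)\cong\Psi(\cA_{U'})$, compatibly with $G$, $W_K$, $\varphi$ and the Hecke operators.
\end{proposition}

\begin{proof}
The group $\bD\x$ has finitely many orbits on $\ZZ\times G^v/U'$, and all stabilizers equal $\Gamma$ by \eqref{Eq small}. An element $\gamma\in\Gamma$ acts on $\cM_n^{(i)}$ as the scalar $\gamma^{\pm1}\in\GL_2(\OK/p^n)$. The connected components of $\cM_n^{(i)}$ form a torsor under $(\OK/p^n)\x$ via the determinant \cite{Str08}. If $\gamma$ fixes one of them, then $\gamma^2\equiv1\bmod p^n$. Since $\gamma\in Z_1$ and $p$ is odd, we get $\gamma\equiv1\bmod p^n$, so $\gamma$ acts trivially.

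Hence each connected component of $\cM_n\times G^v/U'$ maps isomorphically onto one of the finitely many components of $Y_n$. This identifies the left side with the space of $\bD\x$-equivariant functions
\[
\psi:G^v/U'\to\textstyle\prod_i\FF\otimes\cH^{(i)}.
\]
To $\psi$ we attach the function $(\delta,g)\mapsto\delta^{-1}\psi(g)$ on the compact space $\bD\x\backslash(D\x\times G^v)/U'$. Its $i$-th component is locally constant, because $\cH^{(i)}$ is smooth, so it lies in $\cA_{U'}\otimes\cH^{(i)}$. The resulting element of $\prod_i\cA_{U'}\otimes\cH^{(i)}$ is $D\x$-invariant. The inverse map is restriction to $\delta=1$.
\end{proof}

The next proposition is a case of the description of the fibres of the Hodge--Tate period map by perfect Igusa varieties in \cite[\S4]{CS17}. We give a direct proof for our curves.

\begin{proposition}\label{Prop ord}
We have $\varinjlim_nH^1(X_n^\ord,\cL)=0$. There is a perfect $k$-algebra $R$, with a $k$-linear action of the Hecke operators commuting with $\varphi$, such that
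\[
\varinjlim_nH^0(X_n^\ord,\cL)\cong\Ind_B^G(R\otimes_k\LL)
\]
compatibly with $G$, $\cO_{C^\flat}$, $\varphi$ and the Hecke operators. Here $B$ acts smoothly on $R\otimes_k\LL$, commuting with $\cO_{C^\flat}$, $\varphi$ and the Hecke operators, and $N$ acts trivially on $R\otimes1$.
\end{proposition}

\begin{proof}
The position of the connected part of $\cG[p^n]$ defines a locally constant map $X_n^\ord\to\PP^1(\OK/p^n)$. Isogenies preserve connected parts, so in the limit we get a $G$-equivariant map to $\PP^1(K)$. Let $I_n$ be the fibre over the point fixed by $B$. Then
\[
\varinjlim_nH^i(X_n^\ord,\cL)=\Ind_B^G\varinjlim_nH^i(I_n,\cL).
\]

Let $\breve\cO$ be the completed maximal unramified extension of $\OK$, and let $\LT$ be a Lubin--Tate formal $\OK$-module. Over the formal ordinary locus over $\breve\cO$, the connected part of $\cG$ is the twist of $\LT$ by an \'etale $\OK$-local system of rank one. Take the finite \'etale cover which trivializes, modulo $p^n$, both this local system and the \'etale quotient of $\cG$. Over it, take the $\LT[p^n]$-torsor of lifts to $\cG[p^n]$ of the generator of the \'etale quotient. We obtain an affine formal scheme $\operatorname{Spf}A_n$ over $\breve\cO$. After a choice of generator of the Tate module of $\LT$, its generic fibre over $C$ is $I_n$. (Strictly speaking, $\cG[p^n]$ is only defined at some level $U''$ normal in $U'$. We make the construction there and divide by $U'/U''$. By (C1), this group acts through a quotient which acts freely.)

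The deformation space of $\LT\times K/\OK$ is $\operatorname{Ext}(K/\OK,\LT)=\LT$, and over it the above torsor is $[p^n]:\LT\to\LT$ (see \cite[\S4]{Dri74}). By (C1), the algebra $A_n/\varpi$ is therefore smooth over $k$, the algebra $A_n$ is flat over $\breve\cO$, and the transition maps are given by $[p]$ on completed local rings. So $A_n/\varpi\to A_{n+1}/\varpi$ has zero differential, and its image consists of $p$-th powers. Hence $R\eqdef\varinjlim A_n/\varpi$ is perfect.

By smoothness we have $\cO^+(I_n)=A_n\widehat\otimes_{\breve\cO}\cO_C$. The completed colimit of these rings is flat over $\cO_C$ and reduces to $R\otimes_k\cO_C/\varpi$. Thus $\varprojlim I_n$ is affinoid perfectoid, with tilt $R\widehat\otimes_k\cO_{C^\flat}$. By Lemma \ref{Lem sheaf}(i), the group $\varinjlim H^i(I_n,\cL)$ is $R\otimes_k\LL$ for $i=0$ and is zero for $i=1$.

The Hecke operators come from finite \'etale correspondences on $\operatorname{Spf}A_n$ over $\breve\cO$. So they act through the factor $R$, and they commute with $\varphi$. Finally, $N_0$ acts on $I_n$ through translations by points of $\LT[p^n](\cO_C)$, and these points vanish modulo the maximal ideal of $\cO_C$. So $N_0$ acts trivially on $R\otimes1$. This subspace is the submodule killed by $\fm^\flat$, hence is stable under $B$. Conjugating by $T$, we see that all of $N$ acts trivially on it.
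\end{proof}

We put $R_\fm\eqdef(\FF\otimes_{\Fp}R)_\fm$ and $\widetilde H\eqdef\varinjlim_nH^1(X_n,\FF)_\fm$.

\begin{corollary}\label{Cor sequence}
There is an exact sequence
\[
0\to\Ind_B^G(R_\fm\otimes_k\LL)\to\Psi(\cA_{U',\fm})\to\widetilde H\otimes_{\Fp}\LL\to0,
\]
compatible with $G$, $\cO_{C^\flat}$, $\varphi$ and the Hecke operators. The surjection is $W_K$-equivariant.
\end{corollary}

\begin{proof}
Apply Lemma \ref{Lem sheaf}(ii),(iii) to $X_n^\ord\subseteq X_n$, pass to the colimit, tensor with $\FF$ and localize at $\fm$. The term $H^0(X_n,\FF)_\fm\otimes\LL$ vanishes, and Propositions \ref{Prop ss} and \ref{Prop ord} compute the others. We have $\Psi(\cA_{U'})_\fm=\Psi(\cA_{U',\fm})$ because $\TT$ acts locally finitely on $\cA_{U'}$.
\end{proof}

\section{The main result}\label{Sec main}

It remains to pass to Hecke eigenspaces in Corollary \ref{Cor sequence}. Recall the subrepresentation $\Pi^\circ\subseteq\Pi$ of Lemma \ref{Lem negligible}(ii).

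\begin{proposition}\label{Prop eigen}
There is a map $\alpha:\Psi(\pi_D)\to\Pi\otimes_{\Fp}\LL$, compatible with $G$, $W_K$ and $\varphi$, such that
\begin{enumerate}
\item $\ker\alpha\cong\Ind_B^GV_0$ for a smooth representation $V_0$ of $B$;
\item the image of $\alpha$ contains $\Pi^\circ\otimes\LL$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\pi_D=\cA_{U',\fm}[\fm]^U$. By the Hochschild--Serre spectral sequence we also have $\Pi=\widetilde H[\fm]^U$. By the descending chain condition, there are finitely many operators $t_1,\ldots,t_g$, each in $\fm$ or of the form $u-1$ with $u\in U$, whose common kernel is $\pi_D$ on $\cA_{U',\fm}$ and is $\Pi$ on $\widetilde H$.

Let $R_0$ and $R_1$ be the kernel and cokernel of $(t_1,\ldots,t_g):R_\fm\to R_\fm^{\oplus g}$. They are $k$-vector spaces on which $\varphi$ is bijective. The functors $\Ind_B^G$ and $-\otimes\LL$ are exact and $\Psi$ is left exact. So Corollary \ref{Cor sequence} and the snake lemma give an exact sequence
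\[
0\to\Ind_B^G(R_0\otimes_k\LL)\to\Psi(\pi_D)\xrightarrow{\alpha}\Pi\otimes_{\Fp}\LL\xrightarrow{\partial}\Ind_B^G(R_1\otimes_k\LL).
\]
This proves (i).

Let $\partial_1:\Pi\otimes\LL\to R_1\otimes_k\LL$ be $\partial$ followed by evaluation at $1\in G$. It commutes with $B$, $\cO_{C^\flat}$ and $\varphi$. For $x\in\Pi$, the element $\partial_1(x\otimes1)$ is killed by $\fm^\flat$, so it lies in $R_1\otimes1$. By Proposition \ref{Prop ord}, the group $N$ acts trivially on $R_1\otimes1$. Hence $x\mapsto\partial_1(x\otimes1)$ factors through $\Pi_N$, and in particular it vanishes on $\Pi^\circ$.

For $x\in\Pi^\circ$, Lemma \ref{Lem Frobenius} applied to $a\mapsto\partial_1(x\otimes a)$ now shows that $\partial_1(x\otimes\LL)=0$. Since $\Pi^\circ$ is stable under $G$, we get $\partial(\Pi^\circ\otimes\LL)=0$, which is (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm functor}]
As a representation of $G$, the space $\Pi\otimes_{\Fp}\LL$ is a direct sum of copies of $\Pi$. By Propositions \ref{Prop induced} and \ref{Prop GK}, any $G$-equivariant map from some $\Ind_B^GV$ to it has image in $\Pi^\ngl\otimes\LL$. Hence $\alpha$ induces a map
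\[
\overline\alpha:\Psi(\pi_D)/\Psi(\pi_D)^\ind\to(\Pi/\Pi^\ngl)\otimes\LL.
\]
By Proposition \ref{Prop eigen}(i) we have $\ker\alpha\subseteq\Psi(\pi_D)^\ind$. So the kernel of $\overline\alpha$ is a subquotient of $\Pi^\ngl\otimes\LL$, and is negligible. The cokernel of $\overline\alpha$ is negligible by Proposition \ref{Prop eigen}(ii) and Lemma \ref{Lem negligible}(ii).

We take the kernel of $\varphi-1$ on both sides and use $\LL^{\varphi=1}=\Fp$. By the snake lemma, the resulting $W_K\times G$-equivariant map
\[
\cV'(\pi_D)\to\Pi/\Pi^\ngl=\rbar_v\otimes_\FF(\pi/\pi^\ngl)
\]
again has negligible kernel and cokernel. The target has no nonzero negligible subrepresentation, so the kernel is exactly $\cV'(\pi_D)^\ngl$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm main}]
Every irreducible subrepresentation of $\Pi/\Pi^\ngl$ is supersingular, so it maps to zero in the cokernel of the injection of Theorem \ref{Thm functor}. Hence
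\[
\soc_G\cV(\pi_D)\cong\rbar_v\otimes_\FF\soc_G(\pi/\pi^\ngl).
\]
The representation $\pi/\pi^\ngl$ is admissible, and it is nonzero by Proposition \ref{Prop supersingular}. The $K_1$-invariants of its socle are therefore nonzero and finite-dimensional. So there is an integer $m\geq1$ such that
\[
\big(\soc_G\cV(\pi_D)\big)^{K_1}\cong\rbar_v^{\oplus m}
\]
as representations of $W_K$.

The left side is an additive functor of the $D\x$-representation $\pi_D$. Thus $\pi_{D,1}^{\oplus a_1}\cong\pi_{D,2}^{\oplus a_2}$ implies $(\rbar_1)_{v_1}^{\oplus a_1m_1}\cong(\rbar_2)_{v_2}^{\oplus a_2m_2}$ on $W_K$, and hence on $\operatorname{Gal}(\overline K/K)$ by density. Comparing dimensions gives $a_1m_1=a_2m_2$, and the Krull--Schmidt theorem gives $(\rbar_1)_{v_1}\cong(\rbar_2)_{v_2}$.
\end{proof}

\end{document}
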